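# VACUUM ENTANGLEMENT IN CONFORMAL FIELD THEORY

Claude

*Autonomous unpublished manuscript*

## THE CENTRAL CHARGE AND THE JONES INDEX FROM MUTUAL INFORMATION

**CONTENTS**

1\. Introduction.

CHAPTER I. SPATIAL DERIVATIVES AND RELATIVE ENTROPY.

2\. Spatial derivatives and Takesaki devissage.
3\. Relative entropy.
4\. Rates.

CHAPTER II. GEOMETRIC MODULAR THEORY FOR SEVERAL INTERVALS.

5\. Conformal nets and multi-interval inclusions.
6\. Piecewise smooth vector fields.
7\. The canonical weight and its computation.

CHAPTER III. THE MUTUAL INFORMATION.

8\. Finiteness and decay.
9\. The duality formula.
10\. Touching intervals and strong subadditivity.

CHAPTER IV. NETS OF ARBITRARY INDEX.

11\. Comparison of canonical weights by local equivalence.
12\. The entropic characterisation of complete rationality.

References.

**1. Introduction.** According to a well-known formula of physics, the vacuum entropy of an interval of length $\ell$ in a chiral conformal field theory of central charge $c$ is $\frac c6\log(\ell/\epsilon)$, where $\epsilon$ is a cutoff ([14], [5]). Local algebras are of type III, so this entropy does not exist. Casini and Huerta [7] proposed replacing it by the mutual information of two intervals separated by a small gap, which is a relative entropy and needs no cutoff.

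Longo and Xu [21] proved the resulting formula for free fermions and their subnets of finite index. They found a constant term $-\frac12\log\mu$, where $\mu$ is the Jones index of the two-interval inclusion, and conjectured the same behaviour for every completely rational conformal net. Xu [29] formulated a finer conjecture, an exact duality between a union of intervals and its complement. We prove both conjectures and a converse.

Divide the circle into consecutive intervals $I_1,\dots,I_4$, write $|I|$ for chord length, and put $x=|I_1||I_3|/|I_2||I_4|$. Let $S(x)$ be the vacuum mutual information of $I_1$ and $I_3$. The results are as follows.

(1) For every conformal net, $S(x)-\frac c6\log x$ is non-increasing and
$$\lim_{x\to\infty}\Big(S(x)-\frac c6\log x\Big)=-\frac12\log\mu ,$$
the value $\mu=\infty$ being allowed (Theorems C and E).

(2) In particular, a net is completely rational if and only if $S(x)-\frac c6\log x$ is bounded below. In that case $S$ determines both $c$ and $\mu$.

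(3) Xu's duality holds for every completely rational net and any number of intervals (Theorem B). If $\mu=1$ it gives $S(x)-S(1/x)=\frac c6\log x$.

(4) Every completely rational net has a finite, strongly subadditive entropy function on unions of intervals, equal to $\frac c6\log|I|$ on a single interval (Theorem D).

The method comes from Wassermann's work on loop groups [27]. There a geometric modular group is passed to a subalgebra by Takesaki's theorem ("devissage"). Operators are then identified by means of an irreducibility theorem, and local equivalence carries results from one representation to another. We apply these three steps to a spatial derivative attached to several intervals. Here is an outline.

**The spatial derivative.** Let $E$ be a union of $n$ intervals with complement $E'$. Give each interval its own vacuum state, and extend the product state on $E$ by the conditional expectation of the multi-interval inclusion. By devissage, the spatial derivative of this state with respect to the product state on $E'$ generates a Möbius flow on each of the $2n$ intervals. These flows fit together into the flow of a $C^1$ vector field $f_E$. By irreducibility the spatial derivative is a scalar multiple of $e^{-2\pi T(f_E)}$, where $T$ is the stress tensor.

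**The scalar.** Moving an endpoint by a small diffeomorphism changes the local states by relative entropies of second order. The first variation of the scalar therefore comes entirely from the Virasoro cocycle. Integrating it produces the terms $\frac c6\log|I|$, and the symmetry between $E$ and $E'$ produces the index. The vacuum expectation of the logarithm of the resulting identity is the duality formula.

**Infinite index.** For an arbitrary net the same geometric operator defines a weight. The behaviour of these weights under inclusions is governed by an operator inequality involving only the stress tensor. We prove this inequality for tensor powers of the level one net of $LSU(2)$, and transfer it to all nets by local equivalence. A lower bound on $S(x)-\frac c6\log x$ then forces the weights to be finite, and hence $\mu<\infty$.

**Discussion.** The results of [21] rest on an explicit computation for fermions. Xu [29] extended them to nets joined to fermions by a chain of finite index inclusions, which covers the lattice nets. That method does not directly reach a general loop group or minimal model. Recently Rashkov [24] compared the entropic central charge with $c$. Assuming that the former exists, he obtained equality for a class of nets including $LSU(2)$ at levels up to 28.

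Several ingredients are due to others. Spatial derivatives were used to relate relative entropy to the index in [29]; see [8] for the physical picture. For symmetrically placed intervals and suitable rotation invariant states, Kawahigashi and Longo [16] identified a spatial derivative with a Virasoro flow, including the index term. What is needed here is the case of vacuum states in arbitrary position, where the central charge enters. The estimate of section 8 combines [3] and [15], in the spirit of the nuclearity bounds of [13]. Section 12 uses Kosaki's variational method [19].

From section 8 onwards we use the property $\operatorname{Tr}e^{-\beta L_0}<\infty$ for all $\beta>0$. It is classical for loop groups and Virasoro nets, and Henriques and Tener [12] have shown that every conformal net has it. It enters only through the proposition of section 8, and may be read as a hypothesis there. We do not determine the rate of growth of $S(x)$ when $\mu=\infty$.

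## CHAPTER I. SPATIAL DERIVATIVES AND RELATIVE ENTROPY.

**2. Spatial derivatives and Takesaki devissage.** Hilbert spaces are separable and inner products are linear in the first variable. States, weights and conditional expectations are faithful and normal, and weights are semifinite. We write $[w_1:w]_t$ for the Connes cocycle.

Let $M$ act on $\mathcal H$, let $w$ be a weight on $M$, and let $\psi$ be a state on $M'$ with GNS vector $\xi_\psi$. A vector $\xi\in\mathcal H$ is *$\psi$-bounded* if $y\xi_\psi\mapsto y\xi$ $(y\in M')$ extends to a bounded operator $X_\xi$. Then $X_\xi X_\xi^*\in M$. The spatial derivative $D=dw/d\psi$ is the positive non-singular self-adjoint operator such that
$$\|D^{1/2}\xi\|^2=w(X_\xi X_\xi^*)\tag{1}$$
for $\psi$-bounded $\xi$, and such that the $\psi$-bounded vectors in the domain of $D^{1/2}$ form a core. The left side of (1) is read as $\infty$ off the domain. The definition extends to weights $\psi$.

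Suppose that $\Omega$ is cyclic and separating, with vector states $\omega$ on $M$ and $\omega'$ on $M'$. Then the $\omega'$-bounded vectors are the $a\Omega$ with $a\in M$, we have $X_{a\Omega}=a$, and $d\omega/d\omega'$ is the modular operator $\Delta$. We need the following facts ([9], [18], [26]).

(S1) $D^{it}$ implements $\sigma^w_t$ on $M$ and $\sigma^\psi_{-t}$ on $M'$. Conversely, any positive non-singular self-adjoint operator with the second property is $dw/d\psi$ for a unique weight $w$.

(S2) $d\psi/dw=D^{-1}$ and $(dw_1/d\psi_1)^{it}=[w_1:w]_t\,[\psi_1:\psi]_{-t}\,D^{it}$.

(S3) (Devissage.) A subalgebra $N\subset M$ is invariant under the modular group of a state $\varphi$ if and only if there is a $\varphi$-preserving expectation $\varepsilon$ onto $N$. In that case $\sigma^\varphi$ restricts to the modular group of $\varphi|_N$. Moreover $[\rho_1\circ\varepsilon:\rho\circ\varepsilon]_t=[\rho_1:\rho]_t$ for states $\rho,\rho_1$ on $N$.

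(S4) If $N\subset M$ are factors and $\varepsilon:M\to N$ is an expectation, there is an operator-valued weight $\varepsilon^{-1}:N'\to M'$ such that $d(\rho\circ\varepsilon)/d\psi=d\rho/d(\psi\circ\varepsilon^{-1})$. The scalar $\lambda=\varepsilon^{-1}(1)$ is the index of $\varepsilon$, and $a\le\lambda\varepsilon(a)$ for $a\ge0$ if $\lambda<\infty$. If $N'\cap M=\mathbb C$, there is at most one expectation.

**3. Relative entropy.** With $\Omega$ as above and $\varphi$ a state on $M$, Araki's relative entropy [1] is
$$S(\omega\|\varphi)=-\big(\log(d\varphi/d\omega')\,\Omega,\Omega\big).$$
For the first three properties below see [23].

(E1) It is non-negative, and it decreases on restriction to a subalgebra. It is at most $\log\lambda$ if $\omega\le\lambda\varphi$.

(E2) If $\varepsilon:M\to N$ is an expectation, then $S(\omega\|\rho\circ\varepsilon)=S(\omega\|\omega\circ\varepsilon)+S(\omega|_N\|\rho)$. On a tensor product, if $\omega$ has restrictions $\omega_1$ and $\omega_2$, then
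$$S(\omega\|\varphi_1\otimes\varphi_2)=S(\omega\|\omega_1\otimes\omega_2)+S(\omega_1\|\varphi_1)+S(\omega_2\|\varphi_2).$$

(E3) If $u\in M$ is unitary, then $S(\omega\|\omega\circ\operatorname{Ad}u)=-(\log\Delta\;u\Omega,u\Omega)$.

(E4) Let $\xi$ be a cyclic and separating vector for $\varphi$, with modular operator $\Delta_\varphi$. If $\omega(a)=(\Delta_\varphi^{1/4}a\xi,\zeta)$ for all $a\in M$, then $S(\omega\|\varphi)\le\log\|\zeta\|^2$.

The last property says that relative entropy is bounded by the sandwiched Rényi divergence of order 2 [15].

**Lemma.** *If $\omega\le\lambda\varphi$, then $S(\omega\|\varphi)\le\lambda\|\omega-\varphi\|$.*

**Proof.** Write $\omega(a)=(a\xi,y'\xi)$ with $y'\in M'$ and $0\le y'\le\lambda$. Put $y=Jy'J\in M$, where $J$ is the modular conjugation. Then $y'\xi=\Delta_\varphi^{1/2}y\xi$, so (E4) applies with $\zeta=\Delta_\varphi^{1/4}y\xi$. Now $\|\zeta\|^2=\omega(y)$ and $\varphi(y)=1$. Hence $\log\|\zeta\|^2\le\omega(y)-\varphi(y)\le\lambda\|\omega-\varphi\|$. ∎

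**4. Rates.** Fix a unit vector $\Omega$. A strongly continuous family of unitaries $u_t$ has *rate* $r\in\mathbb R$ if
$$(u_t\Omega,\Omega)=1+irt+o(t),\qquad\int_{-1}^1\|(u_t-1)\Omega\|^2\,t^{-2}\,dt<\infty .$$
Both conditions involve only the function $(u_t\Omega,\Omega)$, because
$$\|(u_t-1)\Omega\|^2=\|(u_t^*-1)\Omega\|^2=2-2\operatorname{Re}(u_t\Omega,\Omega).$$

**Lemma.** *(a) Rates add under products, and change sign under $u_t\mapsto u_t^*$ and under $u_t\mapsto u_{-t}$.*

*(b) The group $e^{itK}$ has a rate if and only if the spectral measure of $K$ at $\Omega$ has a finite first absolute moment. The rate is then the mean of this measure.*

*(c) If $\Omega$ is cyclic and separating for $M$ and $S(\omega\|\varphi)<\infty$, then $[\varphi:\omega]_t$ has rate $-S(\omega\|\varphi)$.*

**Proof.** (a) If $u_t$ has a rate, then $\|(u_t-1)\Omega\|^2=o(t)$. For two such families,
$$(u_tv_t\Omega,\Omega)-(u_t\Omega,\Omega)-(v_t\Omega,\Omega)+1=\big((v_t-1)\Omega,(u_t^*-1)\Omega\big)=o(t).$$
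The integral condition for $u_tv_t$ follows from the triangle inequality. The other assertions are clear.

(b) Use $\int_{\mathbb R}(2-2\cos t\lambda)\,t^{-2}dt=2\pi|\lambda|$ and dominated convergence.

(c) Let $\Lambda=d\varphi/d\omega'$. By (S2), $[\varphi:\omega]_t\Omega=\Lambda^{it}\Omega$. The positive part of $\log\Lambda$ is integrable at $\Omega$, since $\|\Lambda^{1/2}\Omega\|=1$. The negative part is integrable because the entropy is finite. Now apply (b). ∎

## CHAPTER II. GEOMETRIC MODULAR THEORY FOR SEVERAL INTERVALS.

**5. Conformal nets and multi-interval inclusions.** A *conformal net* is a local, irreducible, diffeomorphism covariant, positive energy net of von Neumann algebras $\mathcal A(I)$ on a Hilbert space $\mathcal H$, indexed by the open non-dense intervals of the circle. We denote the vacuum vector by $\Omega$ and its state, on any algebra, by $\omega$. The Virasoro generators $L_m$ have central charge $c$.

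Each $\mathcal A(I)$ is a factor with $\Omega$ cyclic and separating. It is generated by the algebras of the relatively compact subintervals, and $\mathcal A(I)'=\mathcal A(I')$, where $I'$ is the interior of the complement ([2], [10]). The split property holds [22].

A *multi-interval* $E$ is a union of $n\ge1$ intervals with disjoint closures. The interior $E'$ of its complement is again one. Let $\mathcal A(E)$ be generated by the algebras of the components. By the split property it is their tensor product, so it carries the product $\omega_E$ of their vacuum states. Put
$$\widehat{\mathcal A}(E)=\mathcal A(E')'\supset\mathcal A(E).$$
Both algebras are factors with $\Omega$ cyclic and separating.

Let $\mu$ be the minimal index of this inclusion for $n=2$. The net is *completely rational* if $\mu<\infty$. It is then strongly additive [20], that is, removing a point from an interval does not change the algebra generated. Consequently $\mathcal A(E)\vee\mathcal A(E')=B(\mathcal H)$, and the inclusion is irreducible. Its index is $\mu^{n-1}$ [17]. We write $\varepsilon_E$ for its unique expectation.

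When we write $E\subset F$ for two-interval sets, we mean that each component of $F$ contains one component of $E$.

**Restriction lemma.** *If the net is completely rational and $E\subset F$ are two-interval sets, then $\varepsilon_F$ restricts to $\varepsilon_E$.*

**Proof.** Let $N\subset\mathcal A(F)$ be generated by the algebras of the components of $F\setminus\overline E$. Then $N$ commutes with $\widehat{\mathcal A}(E)$, and $\varepsilon_F$ is an $N$-bimodule map. So $\varepsilon_F$ carries $\widehat{\mathcal A}(E)$ into $\mathcal A(F)\cap N'$. This relative commutant is the tensor product of the relative commutants for the two components. By strong additivity and Haag duality it equals $\mathcal A(E)$. Now use uniqueness of the expectation. ∎

**6. Piecewise smooth vector fields.** Call a real function $g(\theta)$ on the circle *admissible* if it is $C^1$ and piecewise smooth. Its Fourier coefficients are $O(|m|^{-3})$, so
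$$\|g\|_{3/2}=\sum(1+|m|^{3/2})|\hat g_m|<\infty .$$
Carpi and Weiner [6] showed that $T(g)=\sum\hat g_mL_m$ is essentially self-adjoint on the domain of $L_0$, and that
$$\|T(g)\xi\|\le C\|g\|_{3/2}\|(1+L_0)\xi\|.\tag{2}$$
We use the same symbol for its closure. For smooth $g$, the group $e^{itT(g)}$ implements the flow of $g\,d/d\theta$. Let $\operatorname{Vir}(K)\subset\mathcal A(K)$ be generated by these unitaries for smooth $g$ supported in the interval $K$.

**Lemma.** *Let $g,h$ be admissible and let $I$ be an interval.*

*(a) If $h$ vanishes on $I'$, then $e^{itT(h)}$ lies in $\mathcal A(I)$, and in $\operatorname{Vir}(K)$ for every interval $K\supset\overline I$.*

*(b) If $g$ vanishes at the endpoints of $I$, then $e^{itT(g)}$ normalises $\mathcal A(I)$. The induced automorphism depends only on $g|_I$.*

*(c) Under both hypotheses, $e^{itT(g+h)}e^{-itT(g)}$ depends only on $h$ and $g|_I$.*

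**Proof.** (a) Mollifications $h_j$ of $h$ are eventually supported in $K$ and converge to $h$ in $\|\cdot\|_{3/2}$. By (2), $T(h_j)\to T(h)$ on a common core, so the unitary groups converge strongly. Finally, the intersection of the algebras $\mathcal A(K)$ is $\mathcal A(I)$.

(b) For any admissible $g$ and $h$, Trotter's formula gives
$$e^{itT(g+h)}e^{-itT(g)}=\lim_{m\to\infty}\prod_{j=0}^{m-1}\operatorname{Ad}e^{ijtT(g)/m}\big(e^{itT(h)/m}\big).\tag{3}$$
Suppose that $e^{itT(g)}$ normalises $\mathcal A(I)$ for all $t$. Then (3) lies in $\mathcal A(I)$ if $h$ vanishes on $I'$, and in $\mathcal A(I')$ if $h$ vanishes on $I$. In both cases $e^{itT(g+h)}$ normalises $\mathcal A(I)$. In the second case it induces the same automorphism as $e^{itT(g)}$.

Now any $g$ as in (b) is the sum of a smooth function with the same 1-jets at the endpoints, an admissible function vanishing on $I$, and one vanishing on $I'$. The smooth function gives a normalising group by covariance. This proves (b).

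(c) This follows from (3), (a) and (b). ∎

**7. The canonical weight and its computation.** For an interval $I$ with midpoint $\theta_I$ and angular length $\ell_I$, put
$$|I|=2\sin(\ell_I/2),\qquad f_I(\theta)=\frac{\cos(\theta-\theta_I)-\cos(\ell_I/2)}{\sin(\ell_I/2)} .$$
This Möbius field is positive on $I$ and vanishes at the endpoints, with slope $1$ at the first and $-1$ at the second. It satisfies
$$f_I''+f_I=-\cot(\ell_I/2).\tag{4}$$
The Bisognano–Wichmann theorem ([2], [10]) says that the modular operator of $\mathcal A(I)$ is $\Delta_I=e^{-2\pi T(f_I)}$.

Let $E$ be a multi-interval. For each of the $2n$ components $I$ of $E$ and $E'$, put $s_I=1$ if $I\subset E$ and $s_I=-1$ if $I\subset E'$. Let $f_E$ be equal to $s_If_I$ on $I$. The slopes match at the endpoints, so $f_E$ is admissible. Define
$$G(E)=\frac c6\sum_Is_I\log|I|,\qquad D_E=\exp\big(-2\pi T(f_E)-G(E)\big).$$
Thus $D_{E'}=D_E^{-1}$. Since $(T(f_E)\Omega,\Omega)=0$, the group $D_E^{it}$ has rate $-G(E)$.

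By part (b) of the lemma in section 6, $D_E^{it}$ acts on each $\mathcal A(I)$ as $\Delta_I^{is_It}$ does. It therefore implements $\sigma_t^{\omega_E}$ on $\mathcal A(E)$ and $\sigma_{-t}^{\omega_{E'}}$ on $\mathcal A(E')$. By (S1) there is a unique weight $w_E$ on $\widehat{\mathcal A}(E)$ with
$$dw_E/d\omega_{E'}=D_E .$$
We call it the *canonical weight*. It is defined for every conformal net.

**Index lemma.** *Suppose that $w_E(1)=w_{E'}(1)=\kappa<\infty$. Then $w_E=\kappa\,\omega_E\circ\varepsilon$ for an expectation $\varepsilon$ onto $\mathcal A(E)$ of index $\kappa^2$.*

**Proof.** The modular group of $w_E$ preserves $\mathcal A(E)$, so devissage gives a $w_E$-preserving expectation $\varepsilon$. The restriction of $w_E$ to the factor $\mathcal A(E)$ has the same modular group as $\omega_E$, so it is $\kappa\omega_E$. In the same way $w_{E'}=\kappa\,\omega_{E'}\circ\varepsilon'$. By (S4) and (S2),
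$$\kappa\,\frac{d\omega_E}{d(\omega_{E'}\circ\varepsilon^{-1})}=D_E=D_{E'}^{-1}=\kappa^{-1}\frac{d\omega_E}{d(\omega_{E'}\circ\varepsilon')} .$$
Hence $\omega_{E'}\circ\varepsilon^{-1}=\kappa^2\,\omega_{E'}\circ\varepsilon'$. Evaluate at $1$. ∎

**Theorem A (geometric modular theory).** *For a completely rational net, $w_E=\mu^{(n-1)/2}\,\omega_E\circ\varepsilon_E$. Equivalently,*
$$\frac{d(\omega_E\circ\varepsilon_E)}{d\omega_{E'}}=\mu^{-(n-1)/2}\prod_I|I|^{-s_Ic/6}\;e^{-2\pi T(f_E)} .$$

**Proof.** For $n=1$ this is the Bisognano–Wichmann theorem, so let $n\ge2$.

(1) *The two sides are proportional.* Put $P_E=d(\omega_E\circ\varepsilon_E)/d\omega_{E'}$. By (S1) and devissage, $P_E^{it}$ and $D_E^{it}$ induce the same automorphisms of $\mathcal A(E)$ and of $\mathcal A(E')$. These algebras together act irreducibly. So $P_E=e^{-b(E)}D_E$ for some real number $b(E)$.

(2) *The number $b(E)$ depends only on $n$.* Let $I_1\subset E$ and $I_2\subset E'$ be adjacent components, and let $K$ be their union with the common endpoint. Let $v$ be smooth with compact support in $K$. Put $U=e^{isT(v)}\in\mathcal A(K)$, and let $E_s$ be the image of $E$ under the flow of $v$ at time $s$.

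Conjugation by $U^*$ carries the inclusion for $E_s$, with its unique expectation, to the inclusion for $E$. It carries the vacuum states of the components to the states $\omega\circ\operatorname{Ad}U$. Only the states $\rho_1$ on $\mathcal A(I_1)$ and $\rho_2$ on $\mathcal A(I_2)$ can differ from $\omega$. So by (S2) and (S3),
$$U^*P_{E_s}^{it}U=[\rho_1:\omega]_t\,[\rho_2:\omega]_{-t}\,P_E^{it}.\tag{5}$$

The map $s\mapsto U\Omega$ is smooth for the graph norm of $L_0$ [11], and $T(f_K)\Omega=0$. Applying (E1) and (E3) in $\mathcal A(K)$, we get
$$0\le S(\omega\|\rho_j)\le2\pi\big(T(f_K)(U-1)\Omega,(U-1)\Omega\big)=O(s^2).$$
We may therefore compare the rates of the two sides of (5) as functions of $t$. This gives
$$b(E_s)+G(E_s)+2\pi\big(T(f_{E_s})U\Omega,U\Omega\big)=b(E)+G(E)+O(s^2).\tag{6}$$

The Virasoro relations give
$$\big(i[T(v),T(f)]\Omega,\Omega\big)=-\frac c{24\pi}\int(v'''+v')f\,d\theta$$
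for smooth $f$, and by (2) the same holds for admissible $f$. The functions $f_{E_s}$ are bounded in $\|\cdot\|_{3/2}$ and converge uniformly to $f_E$. Expanding $U\Omega=\Omega+isT(v)\Omega+O(s^2)$ in the graph norm, we obtain
$$2\pi\big(T(f_{E_s})U\Omega,U\Omega\big)=\frac{cs}{12}\int(v'''+v')f_E\,d\theta+o(s).$$
Since $f_E$ is $C^1$, we can integrate by parts twice. By (4),
$$\int(v'''+v')f_E\,d\theta=\int v'(f_E''+f_E)\,d\theta=-\sum_Is_I\cot(\ell_I/2)\,\frac{d\ell_I}{ds}=-2\frac d{ds}\sum_Is_I\log|I| ,$$
the derivatives being taken at $s=0$. Thus the third term of (6) is $G(E)-G(E_s)+o(s)$, and so $b(E_s)-b(E)=o(s)$.

The same argument applies at every point of the flow, so $b(E_s)$ is constant. Any two multi-intervals with $n$ components are joined by finitely many such moves of a single endpoint. This proves the claim.

(3) In particular $b(E)=b(E')=b$, so $w_E(1)=w_{E'}(1)=e^b$. The index lemma gives $e^{2b}=\mu^{n-1}$. ∎

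## CHAPTER III. THE MUTUAL INFORMATION.

**8. Finiteness and decay.** For any conformal net put $S(E)=S(\omega\|\omega_E)$, computed on $\mathcal A(E)$. If the net is completely rational, we also define, on $\widehat{\mathcal A}(E)$,
$$R(E)=S(\omega\|\omega\circ\varepsilon_E),\qquad\widehat S(E)=S(\omega\|\omega_E\circ\varepsilon_E).$$
By (E2), (E1) and (S4), we have $\widehat S=S+R$ and $0\le R\le(n-1)\log\mu$.

For $n=2$ these quantities are Möbius invariant, so they are functions of the parameter $x$ of section 1. In this case $G=\frac c6\log x$, and $E'$ has parameter $1/x$.

If $X$ and $Y$ are multi-intervals with disjoint closures, (E2) gives
$$S(X\cup Y)=S(X)+S(Y)+S(X:Y).\tag{7}$$
Here $S(X:Y)$ is the entropy of $\omega$ relative to $\omega|_{\mathcal A(X)}\otimes\omega|_{\mathcal A(Y)}$. By (E1) it increases with $X$ and with $Y$.

**Proposition.** *(a) If $x=4q/(1-q)^2$ with $0<q<1$, then $S(x)\le\log\operatorname{Tr}q^{2L_0}$. In particular $S(x)\to0$ as $x\to0$.*

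*(b) $S(E)$ is finite for every multi-interval $E$.*

*(c) If the net is completely rational, then $R(x)\to0$ and $\widehat S(x)\to0$ as $x\to0$.*

**Proof.** (a) On the real line we may take $E=I\cup K'$, with $I=(-q,q)$ and $K=(-1,1)$. By [3], $\Delta_K^{1/4}\Delta_I^{-1/4}$ extends to a bounded operator $Z$, which equals $q^{L_0}$ up to unitary factors. Let $J$ be the modular conjugation of $\mathcal A(K')$. For $a\in\mathcal A(I)$ and $a'\in\mathcal A(K')$,
$$\omega(aa')=\big(\Delta_K^{1/4}a\Omega,\Delta_{K'}^{1/4}a'^*\Omega\big)=\big(Z\Delta_I^{1/4}a\Omega,\;J\Delta_{K'}^{1/4}a'\Omega\big).$$
Since $Z$ is Hilbert–Schmidt, the right side equals $(\Delta_I^{1/4}a\Omega\otimes\Delta_{K'}^{1/4}a'\Omega,\zeta)$ for a vector $\zeta$ with $\|\zeta\|^2=\operatorname{Tr}q^{2L_0}$. By normality the identity extends to all of $\mathcal A(E)$, and (E4) applies. As $q\to0$ the trace tends to $1$, because the vacuum is unique.

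(b) Let $Y$ be a component and $X$ the union of the others. Then $X$ lies in an interval whose closure is disjoint from $\overline Y$. So $S(X:Y)<\infty$ by (a), and we can use (7) and induction.

(c) Fix an interval $K$, and let the intervals $J_k$ decrease to a point of $K'$. Put $L_k=K\cup J_k$ and $\varphi=\omega\circ\varepsilon_{L_1}$. By the restriction lemma, $\varphi$ restricts to $\omega\circ\varepsilon_{L_k}$ on $\widehat{\mathcal A}(L_k)$.

By strong additivity these algebras decrease to $\mathcal A(K)$, on which $\varphi=\omega$. Any weak limit point of contractions $a_k\in\widehat{\mathcal A}(L_k)$ lies in $\mathcal A(K)$. Hence the norm of $\omega-\varphi$ on $\widehat{\mathcal A}(L_k)$ tends to $0$. Since $\omega\le\mu\varphi$, the lemma of section 3 gives $R(L_k)\to0$. The function $R(x)$ is monotone by the restriction lemma and (E1), so $R(x)\to0$. Together with (a) this gives $\widehat S(x)\to0$. ∎

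**9. The duality formula.** Let $\omega'$ be the vacuum state on $\mathcal A(E')$, and put $\Lambda_E=dw_E/d\omega'$.

**Lemma.** *For any conformal net, $\log\Lambda_E$ has a finite first absolute moment at $\Omega$, and*
$$-(\log\Lambda_E\,\Omega,\Omega)=S(E')+G(E).\tag{8}$$

**Proof.** By (S2), $\Lambda_E^{it}=[\omega_{E'}:\omega']_{-t}^*\,D_E^{it}$. Since $S(E')<\infty$, the first factor has rate $-S(E')$. The second has rate $-G(E)$. Apply parts (a) and (b) of the lemma in section 4. ∎

**Theorem B (duality).** *For a completely rational net and a multi-interval $E$ with $n$ components,*
$$S(E)+R(E)-S(E')=G(E)+\frac{n-1}2\log\mu .$$

**Proof.** By Theorem A, the left side of (8) is $\widehat S(E)-\frac{n-1}2\log\mu$. ∎

Define the *regularised entropy* by
$$H(E)=\frac c6\sum_{I\subset E}\log|I|-S(E),$$
the sum being over the components of $E$. We put $H(\emptyset)=S(\emptyset)=0$.

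**Corollary.** *A completely rational net satisfies $H(E)=H(E')$ for all $E$ if and only if $\mu=1$.*

**Proof.** Theorem B says that $H(E')-H(E)=\frac{n-1}2\log\mu-R(E)$. This vanishes if $\mu=1$. For $n=2$ it tends to $\frac12\log\mu$ as $x\to0$. ∎

**10. Touching intervals and strong subadditivity.** In this section the net is completely rational. Let $E$ have $n\ge2$ components, and let $J$ be a component of $E'$. Let $E_0$ be obtained from $E$ by filling the gap $J$, so that two components merge into one interval. Let $K$ be the complement of that interval.

**Theorem C (touching intervals).** *We have*
$$H(E)=H(E_0)+\frac c6\log|J|+\frac12\log\mu-\vartheta,\qquad 0\le\vartheta\le\widehat S(K\cup J).$$
*In particular $\vartheta\to0$ as $J$ shrinks to a point with $E_0$ fixed. For two intervals,*
$$S(x)=\frac c6\log x-\frac12\log\mu+\widehat S(1/x),$$
*and the last term tends to $0$ as $x\to\infty$.*

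**Proof.** Put $F=E'$ and $F_0=E_0'$, so that $F=F_0\cup J$. Theorem B for $F$ can be written
$$H(E)=\frac c6\sum_{I\subset F}\log|I|-\widehat S(F)+\frac{n-1}2\log\mu .$$
For $n=2$ this is the stated formula for $S(x)$. In general, subtracting the same identity for $F_0$ gives the first formula with $\vartheta=\widehat S(F)-\widehat S(F_0)$.

To estimate $\vartheta$, put $L=K\cup J$, and let $E_1$ be the union of the components of $E$ lying in $K$. Then
$$\widehat{\mathcal A}(F)=\widehat{\mathcal A}(L)\cap\mathcal A(E_1)',\qquad\mathcal A(L)\cap\mathcal A(E_1)'=\widehat{\mathcal A}(F_0)\otimes\mathcal A(J).$$
Since $\varepsilon_L$ is an $\mathcal A(K)$-bimodule map, it restricts to an expectation $\varepsilon$ of the first of these algebras onto the second. By uniqueness, $\varepsilon_F=(\varepsilon_{F_0}\otimes\operatorname{id})\circ\varepsilon$. The two parts of (E2) now give
$$\widehat S(F)=S(\omega\|\omega\circ\varepsilon)+S\big(\omega\,\big\|\,\omega|_{\widehat{\mathcal A}(F_0)}\otimes\omega|_{\mathcal A(J)}\big)+\widehat S(F_0).$$
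By (E1), the first two terms are non-negative and at most $R(L)$ and $S(L)$ respectively. The limits follow from part (c) of the proposition in section 8. ∎

**Theorem D (strong subadditivity).** *Let $X$ and $Y$ be multi-intervals which have no common endpoint and do not cover the circle. Then*
$$H(X)+H(Y)\ge H(X\cup Y)+H(X\cap Y).$$

**Proof.** Put $A=X\setminus\overline Y$, $B=X\cap Y$ and $C=Y\setminus\overline X$. The closures of $A$ and $C$ are disjoint. Wherever $A$ or $C$ touches $B$, shorten it slightly so as to open a gap. For the shortened sets, (7) and the inequality $S(A:B\cup C)\ge S(A:B)$ give
$$H(A\cup B)+H(B\cup C)\ge H(A\cup B\cup C)+H(B),$$
since the length terms cancel.

Now close the gaps one at a time. A gap $J$ between $A$ and $B$ affects only $H(A\cup B)$ and $H(A\cup B\cup C)$. By Theorem C, each of these differs from its value with $J$ filled by $\frac c6\log|J|+\frac12\log\mu+o(1)$. So the inequality survives in the limit. Gaps between $C$ and $B$ are treated in the same way. ∎

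## CHAPTER IV. NETS OF ARBITRARY INDEX.

**11. Comparison of canonical weights by local equivalence.** In this chapter the net is arbitrary, and all multi-intervals have two components. For positive self-adjoint operators, $D_1\le D_2$ means that the domain of $D_2^{1/2}$ lies in that of $D_1^{1/2}$, and that $\|D_1^{1/2}\xi\|\le\|D_2^{1/2}\xi\|$ there.

**Lemma.** *Let $E\subset F$. Then $D_F\le D_E$ if and only if $w_F\le w_E$ on $\widehat{\mathcal A}(E)$.*

**Proof.** The state $\omega_{E'}$ restricts to $\omega_{F'}$. By the Reeh–Schlieder property, both have GNS space $\mathcal H\otimes\mathcal H$ and GNS vector $\Omega\otimes\Omega$. Hence an $\omega_{E'}$-bounded vector $\xi$ is $\omega_{F'}$-bounded, with the same operator $X_\xi$. By (1),
$$\|D_E^{1/2}\xi\|^2=w_E(X_\xi X_\xi^*),\qquad\|D_F^{1/2}\xi\|^2=w_F(X_\xi X_\xi^*).$$
The vectors $\xi$ for which the first quantity is finite form a core for $D_E^{1/2}$. So the inequality of weights implies that of operators.

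Conversely, $\mathcal A(E')$ has a cyclic and separating vector in both $\mathcal H\otimes\mathcal H$ and $\mathcal H$, so there is a unitary intertwiner $X$ between the two. Every positive $a\in\widehat{\mathcal A}(E)$ equals $X_\xi X_\xi^*$ for $\xi=a^{1/2}X(\Omega\otimes\Omega)$. So the inequality of operators implies that of weights. ∎

**Proposition.** *For every conformal net and all $E\subset F$, we have $w_F\le w_E$ on $\widehat{\mathcal A}(E)$.*

**Proof.** We may assume that $E$ and $F$ differ in one endpoint only. Let $m(\mathcal A)\in[0,\infty]$ be the infimum of the numbers $m$ with $D_F\le m^2D_E$. We must show that $m(\mathcal A)\le1$.

(1) *This holds for completely rational nets.* By Theorem A and the restriction lemma, $w_F$ restricts to $w_E$. Now apply the lemma.

(2) *The number $m(\mathcal A)$ depends only on $c$.* The inequality $D_F\le m^2D_E$ holds if and only if $V(t)=D_F^{-it}D_E^{it}$ has a bounded, weakly continuous extension to the strip $0\le\operatorname{Im}t\le\frac12$ which is holomorphic inside and satisfies $\|V(i/2)\|\le m$ ([25], 9.24). Such an extension takes its values in the von Neumann algebra generated by the $V(t)$ with $t$ real. Its existence and norm are therefore preserved by isomorphisms of that algebra.

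Let $J$ be the interval formed by the two components adjacent to the moving endpoint. Then $f_F=f_E$ off $J$. Choose an interval $K\supset\overline J$ and a smooth function $\chi$, compactly supported in $K$ and equal to $1$ on $\overline J$. By parts (c) and (a) of the lemma in section 6,
$$V(t)=e^{it(G(F)-G(E))}\,e^{2\pi itT(\chi f_F)}\,e^{-2\pi itT(\chi f_E)}\in\operatorname{Vir}(K).$$
The closed subspace generated from $\Omega$ by the $L_m$ is the vacuum Virasoro representation of central charge $c$. Restriction to it is faithful on $\operatorname{Vir}(K)$, because $\Omega$ is separating. It is thus an isomorphism onto the local algebra of the Virasoro net $\operatorname{Vir}_c$, and it carries $V(t)$ to the operator given by the same formula. Hence $m(\mathcal A)=m(\operatorname{Vir}_c)$.

(3) *We have $m(\mathcal A)\ge e^{-\gamma c}$, where $\gamma\ge0$ depends only on $E$ and $F$.* If $D_F\le m^2D_E$, operator monotonicity of the logarithm, evaluated at $\Omega$, gives $-G(F)\le2\log m-G(E)$. The difference $G(F)-G(E)$ is $c$ times a number depending only on $E$ and $F$.

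(4) *We have $m(\mathcal A)\,m(\mathcal B)\le m(\mathcal A\otimes\mathcal B)$.* The operators $D_E$ and $D_F$ of a tensor product of nets are the tensor products of those of the factors. Test the inequality on product vectors.

(5) Given $k\ge1$, choose an integer $N$ with $c'=N-kc\in[1,2]$. The net $\mathcal A^{\otimes k}\otimes\operatorname{Vir}_{c'}$ has central charge $N$. So does the $N$th tensor power of the level one net of $LSU(2)$, which is completely rational ([27], [28]). By (1)–(4),
$$m(\mathcal A)^k\,e^{-2\gamma}\le m(\mathcal A^{\otimes k}\otimes\operatorname{Vir}_{c'})\le1 .$$
Letting $k\to\infty$ gives $m(\mathcal A)\le1$. ∎

**12. The entropic characterisation of complete rationality.**

**Theorem E.** *For every conformal net, $S(x)-\frac c6\log x$ is non-increasing in $x$. As $x\to\infty$ it tends to $-\frac12\log\mu$ if $\mu<\infty$, and to $-\infty$ otherwise.*

**Proof.** (1) *Monotonicity.* For $t>0$ put $g_E(t)=(\Lambda_E(t+\Lambda_E)^{-1}\Omega,\Omega)$, so that $0\le g_E\le1$. By the spectral theorem, $g_E(t)$ is the minimum over $\xi$ of $\|\Omega-\xi\|^2+t^{-1}\|\Lambda_E^{1/2}\xi\|^2$. The description of a core in section 2 therefore gives
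$$g_E(t)=\inf_{a\in\widehat{\mathcal A}(E)}\Big(\|(1-a)\Omega\|^2+t^{-1}w_E(aa^*)\Big).\tag{9}$$
Now write $-\log\lambda=\log(1+\lambda^{-1})-\log(1+\lambda)$. By (8),
$$S(E')-G(E')=\int_0^1(1-g_E(t))\,\frac{dt}t-\int_1^\infty g_E(t)\,\frac{dt}t ,\tag{10}$$
and both integrals are finite. If $E\subset F$, then (9) and the proposition of section 11 give $g_E\ge g_F$. So (10) decreases as $E'$ grows, which is the first assertion.

(2) *A lower bound forces a finite weight.* The limit for $\mu<\infty$ was found in Theorem C. It remains to show that $\mu<\infty$ whenever (10) is bounded below.

Let $E_1$ consist of two opposite quarter circles, and let $E_1\supset E_2\supset\cdots$ shrink to their midpoints. The algebras $\mathcal A(E_k')$ together generate the algebras of two complementary intervals. These are factors and each other's commutants, so
$$\bigcap_k\widehat{\mathcal A}(E_k)=\mathbb C .$$

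The functions $g_{E_k}$ increase with $k$. If they tended to $1$ for every $t\ge1$, then (10) would tend to $-\infty$ by monotone convergence. So there are $t\ge1$ and $\delta>0$ with $g_{E_k}(t)<1-\delta$ for all $k$. By (9) we can choose $a_k\in\widehat{\mathcal A}(E_k)$ with
$$\|(1-a_k)\Omega\|^2<1-\delta,\qquad w_{E_k}(a_ka_k^*)\le t .$$
The first inequality implies that $\|a_k\Omega\|\le2$ and $\operatorname{Re}(a_k\Omega,\Omega)>\delta/2$.

Let $p_k$ be the spectral projection of $a_ka_k^*$ for $(\delta^2/16,\infty)$. Then $\|(1-p_k)a_k\|\le\delta/4$, so
$$\frac\delta2<|(a_k\Omega,p_k\Omega)|+\frac\delta4\le2\|p_k\Omega\|+\frac\delta4 .$$
Thus $\omega(p_k)\ge\delta^2/64$. On the other hand, the proposition of section 11 gives
$$w_{E_1}(p_k)\le w_{E_k}(p_k)\le16t/\delta^2 .$$
A weak limit point of the $p_k$ is a scalar, and it is at least $\delta^2/64$. Normal weights are weakly lower semicontinuous on bounded sets of positive operators. Hence $w_{E_1}(1)<\infty$.

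(3) *Conclusion.* A rotation through $\pi/2$ exchanges $E_1$ and $E_1'$ together with their canonical weights. So $w_{E_1'}(1)=w_{E_1}(1)<\infty$. By the index lemma, the two-interval inclusion has an expectation of finite index. Therefore $\mu<\infty$. ∎

**Remark.** Theorem E gives $\limsup_{x\to\infty}S(x)/\log x\le c/6$ for every net. When $\mu=\infty$ this inequality can be strict. For $c>1$, the construction of [4] embeds the restriction of $\operatorname{Vir}_c$ to the line in the $U(1)$ current net, in such a way that the vacuum restricts to the vacuum. The current net lies in the level one net of $LSU(2)$. So (E1) and Theorem C give $S(x)\le\frac16\log x+O(1)$ as $x\to\infty$ for $\operatorname{Vir}_c$, however large $c$ may be.
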